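\documentclass[a4paper,10pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bp}{\mathbf{p}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\theoremstyle{definition}
\newtheorem{exmp}{Example}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\begin{document}
\title{Analytic twists of modular forms beyond the Weyl exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the sum over $n\asymp t$ of the Fourier coefficients of a cusp form for $\SL_2(\Z)$, twisted by any analytic trace function of conductor $t$, is $O(t^{5/6-1/1884+\epsilon})$. Peyrot's exponent was $7/8$, and the best exponent available for general smooth phases was the Weyl exponent $5/6$. The new ingredient is a large sieve inequality for the phases $\alpha m+\beta\sqrt m$, which we deduce from decoupling.
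\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Peyrot \cite{Pey} introduced analytic trace functions as archimedean counterparts of the trace functions of Fouvry, Kowalski and Michel \cite{FKM}, and proved that they do not correlate with the Fourier coefficients of a Maass form. We show that for every such function the correlation is smaller than the Weyl bound by a fixed power of the conductor.

\subsection{Setup}
Fix a Hecke--Maass cusp form $f$ for $\SL_2(\Z)$, with spectral parameter $t_f$ and normalized Fourier coefficients $\rho_f(n)$. Apart from Voronoi summation, we only use the Rankin--Selberg estimate and the Hardy--Wilton bound (see \cite[Chapter 8]{Iwa} for the latter),
\begin{equation}\label{rs}
\sum_{n\le x}|\rho_f(n)|^2=c_fx+O(x^{3/5+\epsilon}),\qquad \sum_{n\le x}\rho_f(n)\ll x^{1/2+\epsilon}.
\end{equation}
Everything below therefore holds for holomorphic Hecke cusp forms as well.

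\begin{defn}\label{trace}
A family $K_t:\R_{>0}\to\C$, $t\ge2$, is an analytic trace function if there are constants $\sigma>0$ and $0<c_1<c_2$ such that
$$K_t(x)=\frac1{2\pi}\int_\R g_t(\nu)e(f_t(\nu))x^{-\sigma-i\nu}\dd\nu,$$
where $f_t$ is real, $\int_{-1}^1|g_t|\ll1$, and the following hold for $|\nu|\ge1$, uniformly in $t$.
\begin{enumerate}[1.]
\item $g_t^{(j)}(\nu)\ll_j|\nu|^{\sigma-1/2-j}$ for $j\ge0$, and $f_t^{(j)}(\nu)\ll_{j,\epsilon}|\nu|^{1+\epsilon-j}$ for $j\ge2$, $\epsilon>0$.
\item Either
\begin{equation}\label{nonstat}
\Big|f_t'(\nu)-\frac{\log x}{2\pi}\Big|\gg1\qquad\text{for all }x\in[t,2t],
\end{equation}
or else $c_1t\le|\nu|\le c_2t$ and $|f_t''(\nu)|\gg t^{-1}$.
\item If $c_1t\le|\nu|\le c_2t$, then $|f_t''(\nu)-\frac1{2\pi\nu}|\gg t^{-1}$.
\end{enumerate}
\end{defn}

\begin{rmk}
This is \cite[Definition 2]{Pey}, restricted to one vertical line and without the requirements that we do not need, such as analyticity. The upper bounds for the derivatives of $f_t$ are imposed for all $|\nu|\ge1$, which is how they are used in the proof of \cite[Lemma 4]{Pey}.
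\end{rmk}

Let $V$ be smooth and supported in $[1,2]$, with $V^{(j)}\ll_j1$, and put
$$S(t):=\sum_n\rho_f(n)K_t(n)V\Big(\frac nt\Big).$$
The main theorem of \cite{Pey} is that $S(t)\ll t^{7/8+\epsilon}$. By stationary phase, $S(t)$ is essentially a sum of $\rho_f(n)e(F(n))$ over $n\asymp t$, with $|F''|\asymp t^{-1}$. For such sums, Jutila's method \cite{Jut} gives the Weyl bound $t^{5/6+\epsilon}$; see Meurman \cite{Meu} for Maass forms and Huxley \cite[Chapter 10]{Hux} for general phases. Aggarwal, Holowinsky, Lin and Qi \cite{AHLQ} reached the same exponent with a delta method.

More is known for special phases. Holowinsky, Munshi and Qi \cite{HMQ} passed the Weyl barrier for monomial and logarithmic phases whose size is about the $3/2$ power of the length of the sum, or somewhat larger. After an earlier preprint of Munshi \cite{Mun}, Holowinsky, Munshi, Sharma and Streipel \cite{HMSS} obtained $L(\frac12+it,f)\ll t^{1/3-1/174+\epsilon}$. Their saving is larger than ours, but it concerns the twist $n^{-it}$, and no pointwise bound for $L(\frac12+i\nu,f)$ improves on $S(t)\ll t$ when inserted in the integral defining $K_t$. We know of no earlier bound below $t^{5/6}$ for general $K_t$ or general $F$.

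\begin{thm}\label{thm1}
For every analytic trace function $K_t$ we have
$$S(t)\ll t^{5/6-1/1884+\epsilon}.$$
The implied constant depends only on $f$, $\epsilon$, the bounds for $V$ and the constants in Definition \ref{trace}.
\end{thm}

We deduce this from a statement about arbitrary smooth phases.

\begin{thm}\label{thm2}
Let $I\subset[t,2t]$ be an interval and let $F:I\to\R$ be smooth, with
\begin{equation}\label{hypF}
|F''(x)|\asymp t^{-1},\qquad F^{(j)}(x)\ll_{j,\epsilon}t^{1-j+\epsilon}\quad(j\ge3,\ \epsilon>0).
\end{equation}
Then
$$\sum_{n\in I}\rho_f(n)e(F(n))\ll t^{5/6-1/1884+\epsilon},$$
with an implied constant depending only on $f$, $\epsilon$ and the constants in \eqref{hypF}.
\end{thm}

The saving comes from the following inequality, in which no modular form appears.

\begin{thm}\label{thm3}
Let $X\ge1$, $\Delta_1=X^{-62/209}$ and $\Delta_2=X^{-43/209}$. Let $(\alpha_r,\beta_r)$ be points of $\R/\Z\times\R$, with all $\beta_r$ in an interval of length $1$. Assume that for $r\ne r'$ we have $\|\alpha_r-\alpha_{r'}\|\ge\Delta_1$ or $|\beta_r-\beta_{r'}|\ge\Delta_2$. Then for all complex $a_m$,
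$$\sum_r\Big|\sum_{X\le m<2X}a_me\big(\alpha_rm+2\beta_r\sqrt{Xm}\big)\Big|^2\ll_\epsilon X^{1+\epsilon}\sum_m|a_m|^2.$$
\end{thm}

\begin{rmk}
The number of points may be as large as $(\Delta_1\Delta_2)^{-1}=X^{1/2+1/418}$. To exceed $X^{1/2}$ one must use that the points are spread out in two dimensions. Indeed, if $a_m$ is the indicator function of $[X,X+\sqrt X/10]$, then every point of the line $\alpha+\beta=0$ with $|\beta|\le1$ contributes $\gg X^{1/2}\sum|a_m|^2$.
\end{rmk}

\begin{rmk}
One expects the exponent $1/2$ in Theorems \ref{thm1} and \ref{thm2}, and we remain far from it. In Section \ref{sectex} we check that this exponent in Theorem \ref{thm2} would be optimal and would imply the Ramanujan--Petersson conjecture for $f$.
\end{rmk}

\subsection{Outline of proof of Theorem 1}
We begin as Jutila does. Approximating $F'$ by about $R$ Farey fractions and applying Voronoi summation turns $S(t)$ essentially into
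$$\sum_{r\le R}c_r\sum_{m\asymp M}\rho_f(m)e\big(\alpha_rm+2\beta_r\sqrt{Mm}\big),\qquad RM=t,\quad c_r\ll1.$$
If the $R$ exponentials are almost orthogonal, Cauchy's inequality bounds this by $M\sqrt R=\sqrt{tM}$. The normalized inner product of two of them is typically about
$$M^{-1/2}e\Big(-M\frac{(\beta_r-\beta_{r'})^2}{\alpha_r-\alpha_{r'}}\Big).$$
Taking absolute values allows $R=M^{1/2}$, which is the Weyl bound.

To go further we use the oscillation of these inner products. When $\alpha_r$ and $\alpha_{r'}$ are confined to short intervals, a projective change of variables turns the phase into the scalar product of two vectors of sixteen monomials $x^iu^j$ with $i\le2$. As in Vinogradov's method, we apply H\"older's inequality on both sides. The double large sieve of Bombieri and Iwaniec \cite{BI} then leaves a system of inequalities in $38$ points of the plane. These points have no additive structure that we can use. However, the decoupling theorem of Guo and Zorin-Kranich \cite{GZ}, which extends that of Bourgain, Demeter and Guth \cite{BDG}, only needs them to be well spaced. We apply it to seven systems of monomials at successive scales. The spacing is proved on average by the matrix argument of \cite{BI}. In the end we may take $R=M^{1/2+1/418}$, that is, $M=t^{209/314}$.

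Two earlier works pass a similar square-root threshold by using the phases of a Gram matrix. Bourgain, Dilworth, Ford, Konyagin and Kutzarova \cite{BDFKK} do so for a specially constructed set of quadratic phases modulo a prime. De Faveri and Pandey \cite{dFP} do so for a one-parameter family of perturbed square-root phases. They too use duality, Poisson summation and H\"older's inequality, and then conclude with an additive energy estimate for bounded coefficients.

\subsection{Notations}
We write $e(x)=e^{2\pi ix}$ and $\hat\omega(\xi)=\int\omega(v)e(-\xi v)\dd v$. The distance from $\alpha$ to $\Z$ is $\|\alpha\|$, and $\bar a$ is an inverse of $a$ modulo $q$. The norm of a matrix is its operator norm on $\ell^2$. The number $\epsilon>0$ is arbitrarily small and may change from line to line. A quantity is negligible if it is smaller than every fixed negative power of the main parameter, which we always assume to be large.

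\section{Stationary phase integrals}
We collect three standard estimates. The first follows from \cite[Theorems 7.7.1 and 7.7.5]{Hor}.

\begin{lemma}\label{stat}
Let $\phi$ be real and smooth on $[-2,2]$, with $|\phi''|\asymp1$ and $\phi^{(j)}\ll_j1$ for $j\ge3$. Let $w$ be smooth and supported in $[-1,1]$, with $w^{(j)}\ll_j1$. For $\Lambda\ge1$,
$$\int w(s)e(\Lambda\phi(s))\dd s=\frac{w(s_0)e(\Lambda\phi(s_0)\pm1/8)}{\sqrt{\Lambda|\phi''(s_0)|}}+O(\Lambda^{-3/2}).$$
Here $\pm$ is the sign of $\phi''$ and $s_0$ is the zero of $\phi'$. If there is no zero, the main term is omitted.
\end{lemma}

For quadratic phases there is an exact formula. Given $\omega\in C_c^\infty(\R)$ and a real $\lambda\ne0$, put
\begin{equation}\label{omlam}
\omega^\lambda(v):=\int_\R\hat\omega(\xi)e\Big(\xi v-\frac{\xi^2}{4\lambda}\Big)\dd\xi.
\end{equation}

\begin{lemma}\label{fresnel}
For real $y$ we have
$$\int\omega(v)e(\lambda v^2+yv)\dd v=\frac{e(\operatorname{sgn}(\lambda)/8)}{\sqrt{2|\lambda|}}\,e\Big(-\frac{y^2}{4\lambda}\Big)\,\omega^\lambda\Big(-\frac y{2\lambda}\Big).$$
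If $\omega$ is supported in $|v|\ll L$, with $\omega^{(j)}\ll_jL^{-j}$, and $|\lambda|L^2\gg1$, then
$$\omega^\lambda(v)=\omega(v)+O\Big(\frac1{|\lambda|L^2}\Big),\qquad(\omega^\lambda)^{(j)}(v)\ll_{j,A}L^{-j}\Big(1+\frac{|v|}L\Big)^{-A}.$$
\end{lemma}
\begin{proof}
The identity follows from Fourier inversion and the Fresnel integral. For the estimates, rescale to $L=1$. Then $\hat\omega(\xi)e(-\xi^2/4\lambda)$ stays in a bounded subset of the Schwartz space, and $e(-\xi^2/4\lambda)=1+O(\xi^2/|\lambda|)$.
\end{proof}

\begin{lemma}\label{vdc}
Let $X\ge1$ and $\alpha\notin\Z$. If $m$ runs over at most $\ell$ consecutive integers in $[X,2X)$, then
$$\sum_me(\alpha m+\beta\sqrt m)\ll\ell|\beta|^{1/2}X^{-3/4}+(X/\|\alpha\|)^{1/2}.$$
\end{lemma}
\begin{proof}
If $|\beta|\le\|\alpha\|X^{1/2}$, the Kusmin--Landau inequality \cite[Theorem 2.1]{GK} gives $O(\min(X,\|\alpha\|^{-1}))$, which suffices. Otherwise the second derivative of the phase has size $|\beta|X^{-3/2}\ge\|\alpha\|/X$, and we use van der Corput's bound \cite[Theorem 2.2]{GK}.
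\end{proof}

\section{Analysis of $K_t$}
The next lemma reduces Theorem \ref{thm1} to Theorem \ref{thm2}.

\begin{lemma}
If $K_t$ is an analytic trace function, then
$$S(t)\ll t^{2/3}+t^\epsilon\sup_{I,F}\Big|\sum_{n\in I}\rho_f(n)e(F(n))\Big|,$$
where $I$ and $F$ satisfy the hypotheses of Theorem \ref{thm2} with constants depending only on the family.
\end{lemma}
\begin{proof}
Fix a small $\epsilon>0$ and put $Y=t^{1-\epsilon}$. By a smooth partition of unity, split the $\nu$-integral into a piece with $|\nu|\le2t^{1/10}$ and dyadic pieces with $|\nu|\ge t^{1/10}$. Cut the dyadic pieces that meet $c_1t\le|\nu|\le c_2t$ into $O(t^\epsilon)$ pieces supported in intervals $[\nu_0-Y,\nu_0+Y]$.

By \eqref{rs} and partial summation,
$$\sum_n\rho_f(n)n^{-\sigma-i\nu}V(n/t)\ll t^{1/2-\sigma+\epsilon}(1+|\nu|).$$
The first piece thus contributes $O(t^{1/2+3/20+\epsilon})$ to $S(t)$. If \eqref{nonstat} holds throughout one of the other pieces, repeated integration by parts bounds that piece by $O(|\nu|^{-A})$ for every $A$. These pieces are negligible in total.

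Consider a remaining piece, with cutoff $W$, and let $J=[\nu_0-2Y,\nu_0+2Y]$. Both $f_t'$ and $tf_t''$ vary by $O(t^{-\epsilon/2})$ on $J$. If \eqref{nonstat} holds at one point of $J$, it therefore holds on all of $J$ with a smaller constant. So we may assume that on $J$,
\begin{equation}\label{onJ}
|\nu|\asymp t,\qquad|f_t''(\nu)|\asymp|f_t''(\nu_0)|\gg t^{-1},\qquad\Big|f_t''(\nu)-\frac1{2\pi\nu}\Big|\gg t^{-1}.
\end{equation}
Let $I$ be the interval of $x\in[t,2t]$ for which $2\pi f_t'(\nu)=\log x$ has a solution $\nu=\nu(x)\in J$. Substitute $\nu=\nu_0+Ys$ and apply Lemma \ref{stat} with $\Lambda=Y^2|f_t''(\nu_0)|\gg t^{1-2\epsilon}$. Up to an error $O(t^{-1+2\epsilon})$, the piece vanishes off $I$, and on $I$ it equals a constant times
$$\frac{x^{-\sigma}g_t(\nu(x))W(\nu(x))}{|f_t''(\nu(x))|^{1/2}}\,e(F(x)),\qquad F(x):=f_t(\nu(x))-\frac{\nu(x)\log x}{2\pi}.$$
As $\nu(x)$ is monotone, the amplitude has size and total variation $O(1)$, and can be removed by partial summation. Finally $\nu'(x)=(2\pi xf_t''(\nu))^{-1}$, so that
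$$F'(x)=-\frac{\nu}{2\pi x},\qquad F''(x)=\frac{\nu}{2\pi x^2}\Big(1-\frac1{2\pi\nu f_t''(\nu)}\Big).$$
The last bracket has absolute value $\asymp1$ by \eqref{onJ}. By induction $\nu^{(j)}(x)\ll t^{1-j+\epsilon'}$ for every $\epsilon'>0$, and \eqref{hypF} follows.
\end{proof}

\section{Proof of Theorem 3}
Let $Z$ be large and put $N=Z^{43/19}$. We call a finite set $\cP\subset[-15,15]\times[-1,1]$ \emph{well spaced} if every square of side $1/N$ contains $O(1)$ of its points. Put
$$\kappa(i,j)=12-i-2j,\qquad\cD=\{(i,j)\ne(0,0):0\le i\le2,\ j\ge0,\ \kappa(i,j)>0\}.$$
On $\cD$, the function $\kappa$ takes the values $10,8,6,4,2$ for each of $i=0$ and $i=2$, and the values $11,9,7,5,3,1$ for $i=1$. Hence
\begin{equation}\label{vol}
\sum_{(i,j)\in\cD}\kappa(i,j)=96.
\end{equation}
For $\bp=(x,u)$ and a set of indices $\cE$, let $\Phi_\cE(\bp)=(x^iu^j)_{(i,j)\in\cE}$.

\subsection{A mean value estimate}
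For integers $l\ge2$ and $d\ge1$, define
$$\cE(l,d)=\{(i,j):0\le i\le2,\ 0\le j\le l,\ 1\le i+j\le d\},\qquad\cK(\cE)=\sum_{(i,j)\in\cE}(i+j).$$
We use the case $\mathbf k=(2,l)$ of \cite[Theorem 1.1]{GZ}, in its usual form for neighbourhoods of the surface.

\begin{lemma}[Guo--Zorin-Kranich]\label{dec}
Let $\cE=\cE(l,d)$, let $p\ge2$, and let $P$ be a power of $2$. Divide $[0,1]^2$ into $P^2$ equal squares $\tau$. If $G_\tau:\R^\cE\to\C$ has Fourier support within distance $O(P^{-d})$ of $\Phi_\cE(\tau)$, then
$$\Big\|\sum_\tau G_\tau\Big\|_p^p\ll_\epsilon P^{2p-\min(p,\cK(\cE))+\epsilon}\cdot\frac1{P^2}\sum_\tau\|G_\tau\|_p^p.$$
\end{lemma}

\begin{lemma}\label{count}
Let $\cP$ be well spaced. The number of tuples $(x_n,u_n)_{n\le38}\in\cP^{38}$ with
$$\Big|\sum_{n=1}^{19}x_n^iu_n^j-\sum_{n=20}^{38}x_n^iu_n^j\Big|\le Z^{-\kappa(i,j)}\qquad\text{for all }(i,j)\in\cD$$
is $O(N^{76}Z^{-115/2})$.
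\end{lemma}
\begin{proof}
Choose a Schwartz function $\psi$ with $|\psi|\ge1$ on $[-1,1]$ and $\hat\psi$ supported in $[-1,1]$. For $B\subset\R^2$ and $\xi\in\R^\cD$, put
$$G_B(\xi)=\prod_{(i,j)\in\cD}\psi\big(Z^{-\kappa(i,j)}\xi_{ij}\big)\sum_{\bp\in\cP\cap B}e\big(\xi\cdot\Phi_\cD(\bp)\big).$$
Majorizing each inequality by a Fej\'er kernel and using \eqref{vol}, we see that the number of tuples is
\begin{equation}\label{fejer}
\ll Z^{-96}\|G_{\R^2}\|_{38}^{38}\ll Z^{-96}\max_B\|G_B\|_{38}^{38},
\end{equation}
where $B$ runs over half-open unit squares.

Fix a small $\eta>0$ and let $P\asymp Z^\eta$ be a power of $2$. Let $B$ be a square of side $\delta\le1$ that meets $\cP$, with lower left corner $(x_0,u_0)$, and divide it into $P^2$ equal squares $\tau$. Suppose that $\cE=\cE(l,d)\subset\cD$, that $d\le5$, and that
\begin{equation}\label{admiss}
Z^{\kappa(i,j)}\delta^{i+j}\ge P^5\qquad\text{for all }(i,j)\in\cE.
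\end{equation}
We claim that
\begin{equation}\label{step}
\|G_B\|_{38}^{38}\ll_\eta P^{76-\min(38,\cK(\cE))+\eta}\max_\tau\|G_\tau\|_{38}^{38}.
\end{equation}
To see this, freeze the variables $\xi_{ij}$ with $(i,j)\notin\cE$. In the other variables, the Fourier support of $G_\tau$ lies in $\Phi_\cE(\tau)+\{\theta:|\theta_{ij}|\le Z^{-\kappa(i,j)}\}$. By the binomial theorem, an invertible affine map of $\R^\cE$ takes $\Phi_\cE(x,u)$ to $\Phi_\cE(\frac{x-x_0}\delta,\frac{u-u_0}\delta)$. Its linear part takes $\theta$ to a vector whose $(i,j)$ coordinate is
$$\ll\delta^{-i-j}\sum_{i'\le i,\ j'\le j}|\theta_{i'j'}|\ll\delta^{-i-j}Z^{-\kappa(i,j)}\le P^{-5},$$
because $\kappa$ is decreasing in both variables. So Lemma \ref{dec} applies after a modulation and a linear change of variables. Integrating over the frozen variables gives \eqref{step}.

Write $\delta=Z^{-\mu}$, and let $\mu(\cE)$ be the minimum of $\kappa(i,j)/(i+j)$ on $\cE$. Condition \eqref{admiss} holds when $\mu\le\mu(\cE)-6\eta$. We use the following systems; the third row shows a monomial at which the minimum is attained.
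$$\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccccccc}
(l,d)&(4,5)&(3,5)&(4,4)&(3,4)&(2,4)&(3,3)&(2,3)\\\hline
\cK(\cE)&39&30&29&25&18&17&14\\
x^iu^j&xu^4&x^2u^3&u^4&xu^3&x^2u^2&u^3&xu^2\\
\mu(\cE)&3/5&4/5&1&5/4&3/2&2&7/3
\end{array}$$
Apply \eqref{step} for $\delta=1,P^{-1},P^{-2},\dots$, each time with the first system in the table that satisfies \eqref{admiss}, until the squares have side at most $1/N$. This is possible since $43/19<7/3$, and it takes $O(1/\eta)$ steps. A final square contains $O(1)$ points, so it has $\|G_\tau\|_{38}^{38}\ll Z^{96}$. Thus \eqref{fejer} is $\ll_\eta N^{76}Z^{-E+O(\eta)}$, where
$$E=38\cdot\frac35+\frac{30}5+\frac{29}5+\frac{25}4+\frac{18}4+\frac{17}2+14\cdot\frac5{19}=\frac{115}2+\frac{13}{380}.$$
The lemma follows on taking $\eta$ small enough.
\end{proof}

\subsection{A bilinear form}
\begin{prop}\label{bil}
Let $\cP$ and $\cP'$ be well spaced. For either sign, the matrix with entries
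$$e\Big(\pm Z^{11}\,\frac{2xy+Z^{-1}(uy^2+vx^2)}{1-Z^{-2}uv}\Big),\qquad(x,u)\in\cP,\quad(y,v)\in\cP',$$
has norm $O(Z^{9/2+\epsilon})$.
\end{prop}
\begin{proof}
We may take the plus sign. Write $\bp=(x,u)$ and $\bp'=(y,v)$. The phase is
$$\sum_{j\ge0}\Big(2Z^{11-2j}\,xu^j\cdot yv^j+Z^{10-2j}\,u^{j+1}\cdot y^2v^j+Z^{10-2j}\,x^2u^j\cdot v^{j+1}\Big).$$
The terms in which the exponent of $Z$ is not positive form a series $\sum_hc_hA_h(\bp)A'_h(\bp')$ with $|A_h|,|A_h'|\le1$ and $\sum|c_h|\ll1$. The exponential of such a series has the same shape, so these terms change the norm by a bounded factor, and we discard them. What remains is $\Phi(\bp)\cdot\Psi(\bp')$, where $\Phi=\Phi_\cD$ and
$$\Psi_{ij}(\bp')=\binom2iZ^{\kappa(i,j)}y^{2-i}v^{i+j-1}.$$
Note that $(i,j)\mapsto(2-i,i+j-1)$ permutes $\cD$ and preserves $\kappa$.

Let $a$ and $b$ be functions bounded by $1$, supported on $n$ points of $\cP$ and $n'$ points of $\cP'$ respectively. Put
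$$\mathcal B=\sum_{\bp,\bp'}a(\bp)b(\bp')e\big(\Phi(\bp)\cdot\Psi(\bp')\big).$$
Let $k=19$. Let $\mathbf s$ and $\mathbf s'$ run, with multiplicity, over the $n^k$ sums $\Phi(\bp_1)+\dots+\Phi(\bp_k)$ and the $n'^k$ sums $\Psi(\bp'_1)+\dots+\Psi(\bp'_k)$ formed from the two supports. By H\"older's inequality, for suitable $|b_1|\le1$,
$$|\mathcal B|^k\le n'^{\,k-1}\sum_{\bp'}\Big|\sum_\bp a(\bp)e\big(\Phi(\bp)\cdot\Psi(\bp')\big)\Big|^k\le n'^{\,k-1}\sum_{\mathbf s}\Big|\sum_{\bp'}b_1(\bp')e\big(\mathbf s\cdot\Psi(\bp')\big)\Big|,$$
where $\bp'$ stays in the support of $b$. A second application gives, for suitable $|a_2|,|b_2|\le1$,
$$|\mathcal B|^{k^2}\le(nn')^{k(k-1)}\Big|\sum_{\mathbf s,\mathbf s'}a_2(\mathbf s)b_2(\mathbf s')e(\mathbf s\cdot\mathbf s')\Big|.$$

The double large sieve \cite[Lemma 2.4]{BI} states that if $|s_{ij}|\le X_{ij}$ and $|s'_{ij}|\le Y_{ij}$, then the square of the last sum is
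$$\ll\mathcal N\mathcal N'\prod_{(i,j)}(1+X_{ij}Y_{ij}).$$
Here $\mathcal N$ counts the pairs of vectors $\mathbf s$ that differ by at most $(2Y_{ij})^{-1}$ in each coordinate, and $\mathcal N'$ counts the pairs of vectors $\mathbf s'$ that differ by at most $(2X_{ij})^{-1}$. Take $X_{ij}=C$ and $Y_{ij}=CZ^{\kappa(i,j)}$ with a large constant $C$. Lemma \ref{count} bounds both $\mathcal N$ and $\mathcal N'$. By \eqref{vol} and $n,n'\ll N^2$,
$$|\mathcal B|^{2k^2}\ll(nn')^{2k(k-1)}N^{8k}Z^{96-115}\ll(nn')^{k^2}N^{4k^2}Z^{-19}.$$
As $2k^2=19\cdot38$, this says that
$$\mathcal B\ll(nn')^{1/2}N^2Z^{-1/38}=(nn')^{1/2}Z^{9/2}.$$
For arbitrary unit vectors $a$ and $b$, the entries below $Z^{-10}$ contribute $O(1)$. We sort the others into $O(\log Z)$ classes according to their dyadic size, and apply the last bound to each pair of classes.
\end{proof}

\subsection{Application of duality and Poisson}
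We now prove Theorem \ref{thm3}. After splitting the set of points and modulating $a_m$, we may assume that all points lie in $[0,\frac1{10}]^2$. Let $W\ge0$ be smooth, supported in $[\frac12,2]$ and equal to $1$ on $[1,\sqrt2]$. By duality, it suffices to show that the matrix
$$G(r,r')=\frac1X\sum_mW\big(\sqrt{m/X}\big)e\big(\alpha m+2\beta\sqrt{Xm}\big),\qquad\alpha=\alpha_r-\alpha_{r'},\quad\beta=\beta_r-\beta_{r'},$$
has norm $O(X^\epsilon)$. The diagonal entries are $O(1)$. Since $|\alpha|,|\beta|\le\frac1{10}$, the nonzero frequencies in Poisson summation are negligible. With $\omega(v)=2vW(v)$ we obtain
$$G(r,r')=\int\omega(v)e(X\alpha v^2+2X\beta v)\dd v+O(X^{-10}).$$
If $r\ne r'$ and $|\alpha|<\Delta_1$, then $|\beta|\ge\Delta_2$ and the integral is negligible. If $|\alpha|\ge\Delta_1$, then $(X|\alpha|)^{-3/2}\le X^{-1}$, and Lemma \ref{fresnel} gives
\begin{equation}\label{gram}
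G(r,r')=\frac{e(\operatorname{sgn}(\alpha)/8)}{\sqrt{2X|\alpha|}}\,\omega\Big(-\frac\beta\alpha\Big)e\Big(-\frac{X\beta^2}\alpha\Big)+O(X^{-1}).
\end{equation}
The main term of \eqref{gram}, read as $0$ for $\alpha=0$, vanishes in the former case. So \eqref{gram} holds for all $r\ne r'$. There are $O(X)$ points, so the error terms form a matrix of norm $O(1)$.

Decompose the main term smoothly into dyadic ranges $\Delta/2\le|\alpha|\le2\Delta$, where $\Delta_1\ll\Delta\le1$. In such a range $|\beta|\le4\Delta$. Divide the plane into squares of side $\Delta/100$. Each square interacts with $O(1)$ others, and throughout an interacting pair we have $\Delta/3\le|\alpha|\le3\Delta$ and $|\beta|\le5\Delta$. The amplitude is $(X\Delta)^{-1/2}$ times a fixed smooth compactly supported function of $(\alpha/\Delta,\beta/\Delta)$, whose variables we separate by Fourier inversion. It remains to prove that, on an interacting pair of squares,
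\begin{equation}\label{goal}
\text{the matrix }\big(e(-X\beta^2/\alpha)\big)_{r,r'}\text{ has norm }O\big((X\Delta)^{1/2+\epsilon}\big).
\end{equation}

Cut each of the two squares into $\lceil(X\Delta)^{1/11}\rceil$ equal vertical strips. Take one strip from each square, with left edges at $\alpha_0$ and $\alpha_0'$, and let $\beta_0$ be the ordinate of a point of the first square. Put
$$g=\alpha_0-\alpha_0',\qquad Z=(X|g|)^{1/11}\asymp(X\Delta)^{1/11}.$$
Write the points in the two strips as $(\alpha_0+s,\beta_0+b)$ and $(\alpha_0'+s',\beta_0+b')$, and set
$$x=\frac b{g+s},\qquad u=\frac{Zs}{g+s},\qquad y=\frac{b'}{g-s'},\qquad v=\frac{-Zs'}{g-s'}.$$
Then $|x|,|y|\le15$ and $|u|,|v|\le1$. From $g(g+s-s')=(g+s)(g-s')(1-Z^{-2}uv)$ we get the identity
$$-\frac{X(b-b')^2}{g+s-s'}=-\frac{Xb^2}{g+s}-\frac{Xb'^2}{g-s'}+Xg\,\frac{2xy+Z^{-1}(uy^2+vx^2)}{1-Z^{-2}uv}.$$
The first two terms on the right do not affect the norm, and $Xg=\pm Z^{11}$.

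If $(x,u)$ lies in a given square of side $1/N$, then $(s,b)$ lies in a rectangle whose sides are
$$\ll\frac\Delta{ZN}\asymp\Delta(X\Delta)^{-62/209}\le\Delta_1\qquad\text{and}\qquad\ll\frac\Delta N\asymp\Delta(X\Delta)^{-43/209}\le\Delta_2.$$
Hence the points $(x,u)$ are well spaced, and so are the points $(y,v)$. By Proposition \ref{bil}, each pair of strips gives a block of norm $O((X\Delta)^{9/22+\epsilon})$. There are $O((X\Delta)^{1/11})$ blocks in each row and column. This proves \eqref{goal}, and with it Theorem \ref{thm3}.\qed

\section{Proof of Theorem 2}
We fix the parameters
$$M=t^{209/314},\quad R=Q^2=t^{105/314},\quad L=\frac{\sqrt t}R=t^{26/157},\quad H_0=t^{1/1256}.$$
They satisfy
\begin{equation}\label{par}
RM=t,\quad R=M^{105/209},\quad LQ=\sqrt M,\quad H_0^2=\frac R{\sqrt M},\quad t\Big(\frac{H_0}R\Big)^3=t^{-1/1256}.
\end{equation}
Since $\sqrt RM=t^{523/628}=t^{5/6-1/1884}$, our aim is the bound $t^\epsilon\sqrt RM$.

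\subsection{The Farey dissection}
Subtracting an integer multiple of $x$ from $F(x)$, we may assume that $F'\ll1$. By \eqref{rs}, a subinterval of length $O(t^{3/4})$ contributes $O(t^{3/4})$. We may therefore insert a smooth weight $U$ which is supported in $I$, vanishes within $t^{3/4}$ of its endpoints, and satisfies $U^{(j)}\ll_jt^{-3j/4}$.

The Farey arcs of order $Q$ tile $\R$, and the arc around the reduced fraction $a/q$ lies within $1/(qQ)$ of it. Convolving their indicator functions with a bump function of width $1/R$ gives a smooth partition of unity $\sum_{a/q}\chi_{a/q}=1$. Here $\chi_{a/q}$ is supported within $2/(qQ)$ of $a/q$, has total variation $O(1)$, and satisfies $\chi_{a/q}^{(j)}\ll_jR^j$. Put
$$w_{a/q}(z)=U(z^2)\chi_{a/q}\big(F'(z^2)\big),\qquad z>0.$$
By \eqref{hypF}, this function is supported in an interval of length $O(LQ/q)$, and $w_{a/q}^{(j)}\ll_jL^{-j}$.

Let $H\le Q$ be one of $1,2,4,\dots$, and put $Q_1=Q/H$ and $R_1=Q_1^2$. It suffices to prove that
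\begin{equation}\label{TH}
T_H:=\sum_{Q_1/2<q\le Q_1}\sum_{(a,q)=1}\sum_n\rho_f(n)w_{a/q}(\sqrt n)e(F(n))\ll t^\epsilon\sqrt RM.
\end{equation}
Only fractions with $a\ll q$ occur here, and there are $O(R_1)$ of them.

\subsection{Summation formulae}
Given $a/q$ with $q\le Q$, put $\phi(z)=F(z^2)-az^2/q$. Let $z_0>0$ satisfy $z_0^2\in I$ and $F'(z_0^2)-a/q\ll1/(qQ)$, and write
$$\phi(z_0+v)=\phi(z_0)+\phi'(z_0)v+\lambda v^2+E(v).$$
We have
$$\phi'(z_0)=2z_0\Big(F'(z_0^2)-\frac aq\Big)\ll\frac{\sqrt M}q,\qquad|\lambda|=\Big|F'(z_0^2)-\frac aq+2z_0^2F''(z_0^2)\Big|\asymp1,$$
and $\phi^{(j)}\ll t^{1-j/2+\epsilon}$ for $j\ge3$. By the last relation in \eqref{par},
\begin{equation}\label{E}
E^{(j)}(v)\ll_j(H_0L)^{-j}\qquad(j\ge0,\ v\ll H_0L).
\end{equation}
Define
\begin{equation}\label{ab}
\alpha=-\frac{\bar a}q-\frac1{q^2\lambda},\qquad\beta=\frac1q\Big(2z_0-\frac{\phi'(z_0)}\lambda\Big).
\end{equation}

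\begin{lemma}\label{vor}
Let $w$ be smooth, with $w^{(i)}\ll_iL^{-i}$, and supported where $z^2\in I$ and $z-z_0\ll L\min(H_0,Q/q)$. Put
$$\omega_j(v)=(1+v/z_0)^{1/2-j}w(z_0+v)e(E(v)),$$
and let $M_1\asymp Mt^\epsilon$ be a power of $2$. Then $\sum_n\rho_f(n)w(\sqrt n)e(F(n))$ equals
$$\frac{t^{1/4}}{q^{1/2}}\sum_\pm\sum_{0\le j<100}d_j^\pm\sum_{m<M_1}\frac{\rho_f(m)}{m^{1/4+j/2}}\,e(\alpha m\pm\beta\sqrt m)\,\omega_j^\lambda\Big(-\frac{\phi'(z_0)\pm2\sqrt m/q}{2\lambda}\Big)+O(t^{-10}),$$
where the numbers $d_j^\pm\ll1$ do not depend on $m$.
\end{lemma}
\begin{proof}
For $h\in C_c^\infty(\R_{>0})$, the Voronoi formula \cite[Theorem A.4]{KMV} reads
\begin{equation}\label{voronoi}
\sum_n\rho_f(n)e\Big(\frac{an}q\Big)h(n)=\frac1q\sum_\pm\sum_{m\ge1}\rho_f(\pm m)e\Big(\mp\frac{\bar am}q\Big)\int h(x)\mathcal J_\pm\Big(\frac{4\pi\sqrt{mx}}q\Big)\dd x.
\end{equation}
The kernel $\mathcal J_-$ is a multiple of the Bessel function $K_{2it_f}$ and decays exponentially. The kernel $\mathcal J_+$ is a multiple of $J_{2it_f}-J_{-2it_f}$. (For a holomorphic form of weight $k$, $\mathcal J_-=0$ and $\mathcal J_+=2\pi i^kJ_{k-1}$.) For $y\ge1$,
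\begin{equation}\label{hankel}
\mathcal J_+(2\pi y)=\sum_\pm\sum_{0\le j<100}c_j^\pm y^{-1/2-j}e(\pm y)+O(y^{-100}),\qquad c_0^\pm\ne0.
\end{equation}
Take $h(x)=w(\sqrt x)e(\phi(\sqrt x))$. As $\sqrt{mx}/q\ge\sqrt m\,t^{1/4}$, the kernel $\mathcal J_-$ and the error in \eqref{hankel} contribute $O(t^{-10})$. In the other terms substitute $x=(z_0+v)^2$. The integral in \eqref{voronoi} becomes a sum of terms
$$2c_j^\pm\Big(\frac q{2\sqrt m}\Big)^{1/2+j}z_0^{1/2-j}e\Big(\phi(z_0)\pm\frac{2z_0\sqrt m}q\Big)\int\omega_j(v)e(\lambda v^2+yv)\dd v,$$
with $y=\phi'(z_0)\pm2\sqrt m/q$. Lemma \ref{fresnel} now gives the stated formula with $m$ unrestricted.

For $m\ge M_1$, the argument of $\omega_j^\lambda$ is at distance $\gg\sqrt m/q\ge L\sqrt{m/M}$ from the support of $\omega_j$. These terms are negligible, as we see by cutting $\omega_j$ into pieces of length $L$ and using the decay in Lemma \ref{fresnel}.
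\end{proof}

In what follows we fix the sign, the index $j$ and a dyadic range $X\le m<2X$ with $1\le X\ll Mt^\epsilon$. We denote by $\Sigma$ the corresponding contribution to $T_H$. Note that $\sqrt t/q\asymp H\sqrt M$.

\subsection{Application of Cauchy I: small denominators}
Suppose that $H>H_0$. Here the classical argument is enough. Cut each $w_{a/q}$ smoothly into pieces supported in $[z_0-L,z_0+L]$ with $z_0\in L\Z$. Apply Lemma \ref{vor} to each nonzero piece $r=(a/q,z_0)$, and denote the numbers \eqref{ab} by $\alpha_r,\beta_r$. By Cauchy's inequality and \eqref{rs},
$$|\Sigma|^2\ll H\sqrt{MX}\sum_{X\le m<2X}\Big|\sum_rA_r(\sqrt m)e(\alpha_rm\pm\beta_r\sqrt m)\Big|^2,$$
where, by Lemma \ref{fresnel},
$$|A_r(y)|+Y|A_r'(y)|\ll_A\Big(1+\frac{|y-y_r|}Y\Big)^{-A},\qquad Y=\frac{\sqrt M}H,\quad y_r=\mp\frac{q\phi'(z_0)}2.$$
For a fixed fraction the points $y_r$ are $\gg Y$ apart, because $|\phi''|\asymp1$.

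Split the sum over $m$ into $O(Ht^\epsilon)$ blocks, on each of which $\sqrt m$ varies by at most $Y$. On a block, all but $O(t^\epsilon)$ pieces of each fraction are negligible. We have $\alpha_r=-\bar a/q+O(1/R_1)$. Distinct classes $\bar a/q$ modulo $1$ are at least $1/R_1$ apart, and each arises from $O(1)$ fractions. So an arc of length $1/R_1$ contains $\alpha_r$ for only $O(t^\epsilon)$ of the pieces that matter. Also $\beta_r\ll H\sqrt M$.

Open the square and remove the weights by partial summation. Use the trivial bound if $\|\alpha_r-\alpha_{r'}\|\le1/R_1$, and Lemma \ref{vdc} otherwise. A block of $\ell$ integers contributes
$$\ll t^\epsilon\big(R_1\ell+R_1^2X^{1/2}+R_1^2\ell H^{1/2}M^{1/4}X^{-3/4}\big).$$
Summing over the blocks and using $X\ll Mt^\epsilon$, we find that
$$|\Sigma|^2\ll t^\epsilon HM\big(R_1M+R_1^2H\sqrt M\big)=t^\epsilon RM^2\Big(\frac1H+\frac{H_0^2}{H^2}\Big).$$
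This proves \eqref{TH} for $H>H_0$.

\subsection{Spacing}
For $\xi\in F'(I)$, let $x(\xi)\in I$ be the solution of $F'(x)=\xi$. The following is a form of the second spacing estimate of Bombieri and Iwaniec \cite{BI}; see also \cite{Hux}. We include the proof.

\begin{lemma}\label{spacing}
Let $\eta_1,\eta_2>0$. The number of pairs of reduced fractions $a/q,a'/q'\in F'(I)$ with $Q_1/2<q,q'\le Q_1$ and
$$\Big\|\frac{\bar a}q-\frac{\bar a'}{q'}\Big\|\le\eta_1,\qquad\Big|\log\frac{\sqrt{x(a/q)}}q-\log\frac{\sqrt{x(a'/q')}}{q'}\Big|\le\eta_2$$
is $O\big(R_1+R_1^2\eta_1(\eta_1+\eta_2)\big)$.
\end{lemma}
\begin{proof}
Choose the inverses so that $|\bar a/q-\bar a'/q'|\le\eta_1$. With all matrices in $\SL_2(\Z)$, put
$$\gamma=\begin{pmatrix}A&B\\C&D\end{pmatrix}=\begin{pmatrix}a'&*\\q'&\bar a'\end{pmatrix}\begin{pmatrix}a&*\\q&\bar a\end{pmatrix}^{-1}.$$
Then $|C|=|q'\bar a-q\bar a'|\le\eta_1R_1$. With $\xi=a/q$ we have
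$$a'/q'=\gamma\xi,\qquad q'/q=C\xi+D,\qquad q/q'=A-C\,\gamma\xi.$$
It follows that $A,B,D\ll1+|C|$. Since $AD-BC=1$, there are $O(1+|C|)$ matrices $\gamma$ with a given $C$. A pair is determined by $\gamma$ and $\xi$, so bounded values of $C$ contribute $O(R_1)$.

By \eqref{hypF}, the function $h(\xi)=\frac12\log x(\xi)$ has bounded derivative. Extend it to a Lipschitz function on $\R$. The second condition of the lemma is
$$|\log(C\xi+D)+h(\xi)-h(\gamma\xi)|\le\eta_2.$$
On the interval $\frac12\le C\xi+D\le2$, the derivative of the first term is at least $|C|/2$ in absolute value, while the other two terms have Lipschitz constant $O(1)$. For large $|C|$, the fraction $\xi$ is thus confined to an interval of length $O(\eta_2/|C|)$. This leaves $O(1+R_1\eta_2/|C|)$ choices. Summing over $\gamma$ completes the proof.
\end{proof}

\subsection{Application of Cauchy II: large denominators}
Suppose now that $H\le H_0$. We have $t/(qQ)\ll MH_0=o(t^{3/4})$. So if $w_{a/q}$ is not identically zero, then $a/q\in F'(I)$. Apply Lemma \ref{vor} to $w=w_{a/q}$, with $z_0=\sqrt{x(a/q)}$. Then $\phi'(z_0)=0$, and for $r=a/q$ the numbers \eqref{ab} are
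$$\alpha_r=-\frac{\bar a}q+O\Big(\frac1{R_1}\Big),\qquad\beta_r=\frac{2\sqrt{x(a/q)}}q\asymp H\sqrt M.$$

By \eqref{E} and $H_0L\le t^{1/4}$, the function $\omega_j$ has total variation $O(1)$. Hence $\hat\omega_j(\xi)\ll\min(t,|\xi|^{-1})$. Moreover $\int_{|\xi|>1}|\hat\omega_j|$ is negligible, since $\omega_j^{(i)}\ll_iL^{-i}$. Inserting \eqref{omlam} therefore removes the weight $\omega_j^\lambda$, at the cost of a factor $\log t$ and a shift of $\beta_r$ by $O(1)$. Put
$$B=H\sqrt{M/X},\qquad D(\alpha,\beta)=\sum_{X\le m<2X}\rho_f(m)\Big(\frac Xm\Big)^{1/4+j/2}e\big(\alpha m+2\beta\sqrt{Xm}\big).$$
Up to a negligible error, we obtain
$$\Sigma\ll t^\epsilon B^{1/2}\sum_r|D(\alpha_r,\beta_r^*)|\qquad\text{for some}\quad\beta_r^*=\frac{\pm\beta_r+O(1)}{2\sqrt X}\ll B.$$
Note that $B\gg t^{-\epsilon}$.

With $\Delta_1,\Delta_2$ as in Theorem \ref{thm3}, tile $\R/\Z\times\R$ by boxes of width $\asymp\Delta_1$ and height $\Delta_2$. Let $\mathcal C$ be the number of pairs $(r,r')$ whose points $(\alpha_r,\beta_r^*)$ and $(\alpha_{r'},\beta_{r'}^*)$ share a box. In each occupied box, select a point at which $|D|$ is largest. The selected points fall into $O(1+B)$ sets that satisfy the hypotheses of Theorem \ref{thm3}. By Cauchy's inequality, that theorem and \eqref{rs},
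\begin{equation}\label{last}
|\Sigma|^2\ll t^\epsilon B\cdot\mathcal C\cdot BX^2=t^\epsilon H^2MX\,\mathcal C.
\end{equation}

If $r$ and $r'$ share a box, then $\beta_r-\beta_{r'}\ll\Delta_2\sqrt X$. So Lemma \ref{spacing} applies with
$$\eta_1\ll\Delta_1+1/R_1,\qquad\eta_2\ll\Delta_2/B\ll t^\epsilon\Delta_2.$$
Using $\Delta_1\le\Delta_2$ and \eqref{par}, we get
$$\mathcal C\ll t^\epsilon R_1(1+R\Delta_1\Delta_2)=t^\epsilon\frac R{H^2}\Big(1+\Big(\frac MX\Big)^{105/209}\Big)\ll t^\epsilon\frac{RM}{H^2X}.$$
Now \eqref{last} gives $|\Sigma|^2\ll t^\epsilon RM^2$. This proves \eqref{TH} for $H\le H_0$, and completes the proofs of Theorems \ref{thm2} and \ref{thm1}.\qed

\section{Examples}\label{sectex}
\begin{exmp}
Theorem \ref{thm2} puts no condition on $F'$. It therefore bounds $\sum_{n\in I}\rho_f(n)e(t(n/t)^c+\gamma n)$ uniformly in $\gamma\in\R$, for every fixed real $c\ne0,1$.
\end{exmp}

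\begin{exmp}
The motivating example of \cite{Pey} is $K_t(x)=t^{1/2}\Gamma(\frac12+it)J_{it}(x)$. On $[t,2t]$, Stirling's formula and \cite[\S7.13.2]{EMOT} give
$$K_t(x)=\frac{c_t\,e(F(x))}{(1+x^2/t^2)^{1/4}}+O(t^{-1}),\qquad2\pi F(x)=\sqrt{x^2+t^2}-t\operatorname{arsinh}\frac tx,$$
with $c_t\ll1$. Here $2\pi F''(x)=-t^2x^{-2}(x^2+t^2)^{-1/2}$, so \eqref{hypF} holds, and $S(t)\ll t^{5/6-1/1884+\epsilon}$ follows directly from Theorem \ref{thm2}.
\end{exmp}

Finally, the classical resonance with square-root phases shows what the optimal exponent would involve.

\begin{prop}
Suppose that Theorem \ref{thm2} holds with $\theta\ge0$ in place of $\frac56-\frac1{1884}$. Then $\rho_f(k)\ll k^{\theta-1/2+\epsilon}$. In particular $\theta\ge\frac12$.
\end{prop}
\begin{proof}
Let $\Omega$ be smooth and supported in $[11,13]$, with $\sum_{j\in\Z}\Omega(v+j)=1$. Then $\hat\Omega(0)=1$, and $\hat\Omega$ vanishes at all other integers. Take $t=100k$ and
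$$h(x)=(x/k)^{-1/4}\,\Omega\big(\sqrt{x/k}\big)\,e\big(2\sqrt{kx}\big).$$
By hypothesis and partial summation, $\sum_n\rho_f(n)h(n)\ll k^{\theta+\epsilon}$. On the other hand, \eqref{voronoi} with $q=1$, together with \eqref{hankel} and $\rho_f(m)\ll m^{1/2}$, gives
$$\sum_n\rho_f(n)h(n)=c_0^-\sqrt{2k}\sum_m\rho_f(m)\Big(\frac km\Big)^{1/4}\hat\Omega\big(2\sqrt{mk}-2k\big)+O(1).$$
Since $2\sqrt{mk}-2k=m-k+O((m-k)^2/k)$ and $\hat\Omega$ is a Schwartz function, the right side is $c_0^-\sqrt{2k}\,\rho_f(k)+O(1)$. This proves the first claim, and the second follows from \eqref{rs}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AHLQ} K. Aggarwal, R. Holowinsky, Y. Lin and Z. Qi, \emph{A Bessel delta method and exponential sums for $\GL(2)$}, Q. J. Math. 71 (2020), 1143--1168.
\bibitem{BI} E. Bombieri and H. Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 13 (1986), 449--472.
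\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) 184 (2016), 633--682.
\bibitem{BDFKK} J. Bourgain, S. Dilworth, K. Ford, S. Konyagin and D. Kutzarova, \emph{Explicit constructions of RIP matrices and related problems}, Duke Math. J. 159 (2011), 145--185.
\bibitem{EMOT} A. Erd\'elyi, W. Magnus, F. Oberhettinger and F. G. Tricomi, \emph{Higher transcendental functions, Vol. II}, McGraw-Hill, 1953.
\bibitem{dFP} A. de Faveri and M. Pandey, \emph{The sixth moment of the Riemann zeta function}, arXiv:2610.01035.
\bibitem{FKM} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{Algebraic twists of modular forms and Hecke orbits}, Geom. Funct. Anal. 25 (2015), 580--657.
\bibitem{GK} S. W. Graham and G. Kolesnik, \emph{Van der Corput's method of exponential sums}, Cambridge University Press, 1991.
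\bibitem{GZ} S. Guo and P. Zorin-Kranich, \emph{Decoupling for moment manifolds associated to Arkhipov--Chubarikov--Karatsuba systems}, Adv. Math. 360 (2020), 106889; arXiv:1811.02207.
\bibitem{HMQ} R. Holowinsky, R. Munshi and Z. Qi, \emph{Beyond the Weyl barrier for $\GL(2)$ exponential sums}, arXiv:2104.05157.
\bibitem{HMSS} R. Holowinsky, R. Munshi, P. Sharma and J. Streipel, \emph{Sub-Weyl bound for $\GL(2)$ via trivial delta}, arXiv:2503.00656.
\bibitem{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.
\bibitem{Hux} M. N. Huxley, \emph{Area, lattice points, and exponential sums}, Oxford University Press, 1996.
\bibitem{Iwa} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., American Mathematical Society, 2002.
\bibitem{Jut} M. Jutila, \emph{Lectures on a method in the theory of exponential sums}, Tata Institute Lectures on Mathematics and Physics 80, Springer, 1987.
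\bibitem{KMV} E. Kowalski, Ph. Michel and J. VanderKam, \emph{Rankin--Selberg $L$-functions in the level aspect}, Duke Math. J. 114 (2002), 123--191.
\bibitem{Meu} T. Meurman, \emph{On the order of the Maass $L$-function on the critical line}, in Number theory, Vol. I (Budapest, 1987), North-Holland, 1990, 325--354.
\bibitem{Mun} R. Munshi, \emph{Sub-Weyl bounds for $\GL(2)$ $L$-functions}, arXiv:1806.07352.
\bibitem{Pey} A. Peyrot, \emph{Analytic twists of modular forms}, arXiv:1608.08044.
\end{thebibliography}

\end{document}
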